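\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mc}{\mathcal}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\tL}{\widetilde{\mathbf{L}}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tS}{\widetilde{\mathbf{S}}}
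\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bb}{{\boldsymbol{\beta}}}
\newcommand{\tn}{{\tilde\nu}}
\newcommand{\pl}{\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\Up}{\Upsilon}

\begin{document}

\title[Eigenfunctions and higher equations of motion in Liouville CFT]
{Completeness of the eigenstates and the higher equations of motion for Liouville conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baverez, Guillarmou, Kupiainen, Rhodes and Vargas showed that the eigenstates of the Liouville Hamiltonian are the Virasoro descendants of an entire family of primary states $\Psi_\alpha$. We prove that these states and their derivatives in $\alpha$ span all generalized eigenfunctions of exponential growth, and that there is exactly one primary state, up to a scalar, for each conformal weight. We then prove Zamolodchikov's higher equations of motion, with their exact constants, at every point of the Kac table and for every $\gamma\in(0,2)$. In the probabilistic theory these equations had been studied only up to level two.
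\end{abstract}

\maketitle

\section{Introduction and main results}

Liouville conformal field theory depends on a coupling constant $\gamma\in(0,2)$ and a cosmological constant $\mu>0$. Throughout the paper we write
\[
b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad c_L=1+6Q^2,\qquad \Delta_\alpha=\frac\alpha2\Big(Q-\frac\alpha2\Big).
\]
The correlation functions were constructed probabilistically in \cite{DKRV}, the structure constants were identified with the DOZZ formula in \cite{KRV}, and the Hamiltonian $\bH$ was diagonalized in \cite{GKRV} by a family of eigenstates $\Psi_{\alpha,\nu,\tn}$ indexed by $\alpha\in Q+i\R_+$ and two Young diagrams. Baverez, Guillarmou, Kupiainen, Rhodes and Vargas \cite{BGKRV} then constructed two commuting representations $(\bL_n)$, $(\tL_n)$ of the Virasoro algebra with central charge $c_L$. Their main result on the eigenstates \cite[Theorem 1.2]{BGKRV} says that $\Psi_{\alpha,\nu,\tn}$ is a descendant of the primary state $\Psi_\alpha$, is entire in $\alpha$, and satisfies a reflection formula under $\alpha\mapsto2Q-\alpha$. Outside a discrete set of real $\alpha$, these states span a tensor product of two Verma modules. This structure underlies the later work on the semigroup of annuli and on conformal blocks \cite{BGKR,BGKRX}.

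That theorem does not say whether $\bH$ has other eigenfunctions of exponential growth, nor what happens at the degenerate weights. On the second question, Baverez and Wu proved in \cite{BW1} that the singular vectors vanish. In \cite{BW2} they studied, at level two, the finer relations predicted by Zamolodchikov \cite{Za}, known as the \emph{higher equations of motion}, and they left the general case as an open question. Boundary versions at level two are treated in \cite{BW2,Ce}. In this paper we answer the first question and prove the bulk equations at all levels.

\subsection{Hilbert space and weighted spaces}
The Hilbert space is $\mc H=L^2(\R\times\Omega_\T,\dd c\otimes\mathbb P_\T)$, where $\mathbb P_\T$ is the law of the Gaussian free field $\varphi=\sum_{n\neq0}\varphi_ne^{in\theta}$ on the unit circle $\T$. Its scalar product $\cjg\cdot,\cdot\cjd$ is linear in the first variable. Formally,
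\[
\bH=\bL_0+\tL_0=-\tfrac12\pl_c^2+\tfrac12Q^2+\mathbf P+\mu e^{\gamma c}\int_0^{2\pi}e^{\gamma\varphi(\theta)}\dd\theta ,
\]
where $\mathbf P$ is an Ornstein--Uhlenbeck operator on $L^2(\Omega_\T)$. The eigenspaces $\cF_j=\ker(\mathbf P-j)$, $j\geq0$, are finite dimensional, and their algebraic sum $\cF$ is the space of polynomials in the $\varphi_n$.

Let $\mc D(\cQ)$ be the domain of the quadratic form $\cQ$ of $\bH$, and $\mc D'(\cQ)$ its dual. Fix a smooth nondecreasing function $\rho$ with $\rho(c)=c$ for $c\leq-1$ and $\rho(c)=0$ for $c\geq0$. For $a\in\R$ set
\[
\cE_a=e^{-a\rho}\mc D(\cQ),\qquad \cE'_a=e^{-a\rho}\mc D'(\cQ),\qquad \cE=\bigcup_{a\in\R}\cE_a .
\]
The operators $\bH,\bL_n,\tL_n$ are bounded from $\cE_a$ to $\cE_a'$, and $\Psi_{\alpha,\nu,\tn}\in\cE_a$ when $|\Re\alpha-Q|<a$.

\subsection{Eigenfunctions and highest weight states}
Let $l(x)=\Gamma(x)/\Gamma(1-x)$ and $\Lambda=\pi\mu\, l(b^2)$. We normalize the primary states by
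\begin{equation}\label{defN}
\widehat\Psi_\alpha=\frac{\Psi_\alpha}{N(\alpha)},\qquad N(Q-x)=\frac{x\,\Lambda^{x/\gamma}}{\Gamma(1+bx)\Gamma(1+x/b)} .
\end{equation}
The family $\widehat\Psi_\alpha$ is entire, never vanishes, and satisfies $\widehat\Psi_{2Q-\alpha}=\widehat\Psi_\alpha$ (Lemma \ref{lem:hat}).

We call $u\in\cE$ \emph{primary of weights} $(\Delta,\tilde\Delta)$ if $\bL_0u=\Delta u$, $\tL_0u=\tilde\Delta u$, and $\bL_nu=\tL_nu=0$ for all $n>0$. We call $u$ a \emph{generalized eigenfunction} if, for some $\lambda\in\C$, the iterates $(\bH-\lambda)^mu$, $m\geq0$, belong to $\cE$ and vanish for large $m$. Our first result is the following.

\begin{theorem}\label{th:complete}
Let $\gamma\in(0,2)$.\\
1) For all $\lambda\in\C$ and $a>0$,
\[
\dim\{u\in\cE_a\,|\,\bH u=\lambda u\}=\sum_{j\,:\,\Re\kappa_j<a}\dim\cF_j,\qquad\text{where }\kappa_j=\sqrt{Q^2+2j-2\lambda},\quad \Re\kappa_j\geq0 .
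\]
2) Every generalized eigenfunction is a finite linear combination of the states $\pl_\alpha^m\Psi_{\alpha,\nu,\tn}$ with $\alpha\in\C$ and $m\geq0$.\\
3) The space of primary states of weights $(\Delta,\tilde\Delta)$ is $\{0\}$ if $\Delta\neq\tilde\Delta$. It is the line $\C\widehat\Psi_\alpha$ if $\Delta=\tilde\Delta=\Delta_\alpha$.
\end{theorem}

No value of $\lambda$ or $\alpha$ is excluded. In particular the formula in 1) remains valid at the degenerate weights, where the $\Psi_{\alpha,\nu,\tn}$ become linearly dependent.

\subsection{Degenerate weights and higher equations of motion}
For $r,s\in\Z$ let $\alpha_{r,s}=Q-rb-s/b$. When $r,s\geq1$, the Verma module of weight $\Delta_{\alpha_{r,s}}$ has a singular vector at level $rs$. It is created by an operator $\bS_{r,s}=\bL_{-1}^{rs}+\cdots$, for instance $\bS_{2,1}=\bL_{-1}^2+b^2\bL_{-2}$, and its weight is $\Delta_{\alpha_{r,s}}+rs=\Delta_{\alpha_{-r,s}}$. We write $\tS_{r,s}$ for the same expression in the $\tL_{-n}$, and $\Psi'_\alpha=\pl_\alpha\Psi_\alpha$. Finally, let
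\[
\Pi_{r,s}=\prod_{\substack{|j|<r,\ |k|<s\\ (j,k)\neq(0,0)}}\Big(jb+\frac kb\Big).
\]

\begin{theorem}\label{th:hem}
For all $\gamma\in(0,2)$ and all integers $r,s\geq1$, the following identity holds in $\cE_a$ for $a>rb+s/b$:
\begin{equation}\label{hem}
\bS_{r,s}\tS_{r,s}\Psi'_{\alpha_{r,s}}=\widehat B_{r,s}\,\widehat\Psi_{\alpha_{-r,s}},\qquad
\widehat B_{r,s}=\frac{\Lambda^{(rb+s/b)/\gamma}\;b^{2(r-s)}\;\Pi_{r,s}}{\Gamma(1-s+rb^2)\,\Gamma(1-r+s/b^2)} .
\end{equation}
The left-hand side vanishes if and only if $b^2=k/j$ for some integers $1\leq j\leq r$, $1\leq k\leq s$ with $(j,k)\neq(r,s)$.
\end{theorem}

Unless $s-rb^2$ is a nonpositive integer, \eqref{hem} can be rewritten using \eqref{defN} as
\begin{equation}\label{hemZ}
\bS_{r,s}\tS_{r,s}\Psi'_{\alpha_{r,s}}=B_{r,s}\Psi_{\alpha_{-r,s}},\qquad B_{r,s}=\Lambda^r\,b^{1+2r-2s}\,l(s-rb^2)\,\Pi_{r,s}.
\end{equation}
This is the prediction \cite[(4.5) and (5.17)]{Za}. For $r=s=1$ it is the Liouville equation $\bL_{-1}\tL_{-1}\Psi_0'=\pi\mu b\,\Psi_\gamma$.

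\begin{remark}
For $(r,s)=(1,2)$, and for $(r,s)=(2,1)$ with $\gamma<\sqrt2$, formula \eqref{hemZ} is due to Baverez and Wu \cite[Theorem 1.1]{BW2}, with the same constants. Theorem \ref{th:hem} gives the general equation asked for in their Open question 2. It also settles the critical case $\gamma=\sqrt2$ of their Open question 1, where it reads $\bS_{2,1}\tS_{2,1}\Psi'_{\alpha_{2,1}}=\frac14\pi^2\mu^2\,\Psi'_Q$.

In one case the two results disagree. For $\gamma>\sqrt2$, the arXiv version of \cite[Theorem 1.1]{BW2} states that $\bS_{2,1}\tS_{2,1}\Psi'_{\alpha_{2,1}}=0$, because of a freezing phenomenon. By Theorem \ref{th:hem} this state is a nonzero multiple of $\Psi_{4/\gamma-\gamma/2}$, as Zamolodchikov predicted. We have not traced the discrepancy to a particular step of \cite{BW2}. Our proofs use no result from \cite{BW1,BW2}.
\end{remark}

\subsection{Application to correlation functions}
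Let $\bb=(\beta_1,\dots,\beta_n)\in(-\infty,Q)^n$, and let $\bz=(z_1,\dots,z_n)$ be distinct points of $\C\setminus\{0\}$. For $\alpha<Q$ with $\alpha+\sum_i\beta_i>2Q$, consider the correlation function on the sphere and the differential operators
\[
G_\alpha(\bz)=\Big\cjg V_\alpha(0)\prod_{i=1}^nV_{\beta_i}(z_i)\Big\cjd_{\gamma,\mu},\qquad
D_m=\sum_{i=1}^n\big(-z_i^{1-m}\pl_{z_i}+(m-1)\Delta_{\beta_i}z_i^{-m}\big).
\]
Let $D_{r,s}$ be obtained from $\bS_{r,s}$ by replacing each $\bL_{-m}$ with $D_m$, and let $\bar D_{r,s}$ be its complex conjugate. Put $\widehat G_\alpha=G_\alpha/N(\alpha)$, understood as a limit when $\alpha=Q$.

\begin{corollary}\label{cor:pde}
Let $r,s\geq1$ and $\alpha'=Q-|rb-s/b|$, and assume that $\alpha_{r,s}+\sum_i\beta_i>2Q$. Then, in the sense of distributions,
\[
D_{r,s}\bar D_{r,s}\,\pl_\alpha G_\alpha\big|_{\alpha=\alpha_{r,s}}=\widehat B_{r,s}\,\widehat G_{\alpha'} .
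\]
\end{corollary}

\subsection{Method and organization of the paper}
The outline of the proof of Theorem \ref{th:hem} is Zamolodchikov's \cite{Za}. He observed that the left-hand side of \eqref{hem} is primary, identified it with the exponential field of the same weight, and read off the constant from the DOZZ formula. Two steps of this argument need a proof in the probabilistic theory.

The first is the uniqueness of primary states. After collecting known results in Section \ref{sec:known}, we prove it in Section \ref{sec:asympt}, together with the rest of Theorem \ref{th:complete}, by attaching to each eigenfunction a leading term as $c\to-\infty$. This idea is familiar from harmonic analysis on symmetric spaces. We implement it with an Agmon estimate \cite{Ag} and with the splitting into low and high modes of $\mathbf P$ used in \cite[Section 6]{GKRV}.

The second is the computation of the constant. Since $\alpha_{r,s}\leq0$, no three-point function containing $V_{\alpha_{r,s}}$ satisfies the Seiberg bounds. In Section \ref{sec:fusion} we recover the continued DOZZ constant from a correlation function with many insertions, as the coefficient of a subleading term when two points merge. Terms of this type were found at leading order in \cite{BWo}. Here we reach them by analytic interpolation in $\alpha$, which avoids any estimate on conformal blocks with complex parameters. Theorem \ref{th:hem} and Corollary \ref{cor:pde} are proved in Section \ref{sec:hem}.

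\section{Liouville operators and their eigenstates}\label{sec:known}

This section states the results of \cite{GKRV,BGKRV} that we use and draws two simple consequences.

\subsection{Quadratic forms}
Let $\mc C_{\exp}$ be the space of smooth functions of $c$ and finitely many $\varphi_n$ which, together with their derivatives, decay faster than any exponential in $c$ and grow at most polynomially in the $\varphi_n$. For $F\in\mc C_{\exp}$ define $JF\in L^2(\R\times\Omega_\T\times[0,2\pi])$ by
\[
(JF)(c,\varphi,\theta)=\sqrt\mu\,e^{\gamma c/2}F\big(c,\varphi-\gamma\ln|e^{i\cdot}-e^{i\theta}|\big).
\]
The potential is defined through the Girsanov shift \cite[Section 3.1]{BGKRV}. In our notation this means
\begin{equation}\label{forms}
\begin{split}
\cQ(F,F')&=\tfrac12\cjg\pl_cF,\pl_cF'\cjd+\cjg(\tfrac12Q^2+\mathbf P)F,F'\cjd+\cjg JF,JF'\cjd,\\
\cjg\bL_nF,F'\cjd&=\cjg\bL^0_nF,F'\cjd+\tfrac12\cjg e^{in\theta}JF,JF'\cjd ,
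\end{split}
\end{equation}
and similarly for $\tL_n$ with $e^{-in\theta}$. The superscript $0$ denotes the free field operators, obtained for $\mu=0$.

The form $\cQ$ is closable, and $\mc D(\cQ)$ is the closure of $\mc C_{\exp}$. Hence $J$ extends continuously to $\mc D(\cQ)$. Since $J$ commutes with multiplication by functions of $c$, it maps $\cE_a$ to $e^{-a\rho}L^2$. The formulas \eqref{forms} and the relation $\bL_n^*=\bL_{-n}$ extend to $F\in\cE_a$, $F'\in\cE_{-a}$; see the proof of \cite[Corollary 3.4]{BGKRV}. For $h\in\cF$ and a function $k$ of $c$, the definition of $J$ gives
\begin{equation}\label{Jbound}
\|J(kh)(c)\|_{L^2(\Omega_\T\times[0,2\pi])}\leq C_h\,e^{\gamma c/2}|k(c)| .
\end{equation}
Finally, $\bH$ has no eigenvector in $\mc H$, and $e^{-t\bH}$ maps $e^{-a\rho}\mc H$ into $\cE_a$ for all $t>0$ and $a\in\R$ \cite[Lemmas 6.2 and 6.5]{GKRV}.

\subsection{Free field modules}
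We refer to \cite[Section 3.2.3]{BGKRV} for the following facts. For $h\in\cF$ one has $\bL_n^0(e^{(\alpha-Q)c}h)=e^{(\alpha-Q)c}\bL_n^{0,\alpha}h$, where $\bL_n^{0,\alpha}$ acts on $\cF$ and $(\bL_n^{0,\alpha})^*=\bL_{-n}^{0,2Q-\bar\alpha}$. The same holds for $\tL_n^0$. For a Young diagram $\nu=(\nu_1,\dots,\nu_k)$ write $\bL_{-\nu}=\bL_{-\nu_k}\cdots\bL_{-\nu_1}$. The polynomials
\[
\cQ_{\alpha,\nu,\tn}=\bL^{0,\alpha}_{-\nu}\tL^{0,\alpha}_{-\tn}1,\qquad|\nu|+|\tn|=j,
\]
form a basis of $\cF_j$ unless $\alpha=\alpha_{r,s}$ for some $r,s\geq1$.

\begin{lemma}\label{lem:free}
Let $\Re\alpha\leq Q$. If $h\in\cF$ satisfies $\bL_n^{0,\alpha}h=\tL_n^{0,\alpha}h=0$ for all $n>0$, then $h$ is constant.
\end{lemma}
\begin{proof}
Taking adjoints, we see that $h$ is orthogonal to $\cQ_{2Q-\bar\alpha,\nu,\tn}$ whenever $|\nu|+|\tn|\geq1$. Since $\Re(2Q-\bar\alpha)\geq Q$, these polynomials span $\bigoplus_{j\geq1}\cF_j$.
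\end{proof}

\subsection{Liouville eigenstates}
The following properties are contained in \cite[Theorems 1.2, 4.4, 4.5 and Proposition 3.6]{BGKRV}.

\begin{itemize}
\item[(E1)] The map $\alpha\mapsto\Psi_{\alpha,\nu,\tn}=\bL_{-\nu}\tL_{-\tn}\Psi_\alpha\in\cE_a$ is holomorphic in the strip $|\Re\alpha-Q|<a$. Moreover $\Psi_\alpha=R(\alpha)\Psi_{2Q-\alpha}$, and the reflection coefficient can be written $R(\alpha)=N(\alpha)/N(2Q-\alpha)$.
\item[(E2)] The operators $\bL_n,\tL_n$ act on the $\Psi_{\alpha,\nu,\tn}$ by the same formulas as on the standard basis of the tensor product of two Verma modules of weight $\Delta_\alpha$. The coefficients in these formulas are polynomials in $\Delta_\alpha$, so by continuity this holds for every $\alpha\in\C$.
\item[(E3)] Fix $\chi\in C^\infty(\R)$ with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. If $\Re\alpha<Q$, then $\Psi_{\alpha,\nu,\tn}-\chi(c)e^{(\alpha-Q)c}\cQ_{\alpha,\nu,\tn}\in\cE_a$ for some $a<Q-\Re\alpha$.
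\item[(E4)] For $u,u'\in\mc H$ one has $\cjg u,u'\cjd=\sum_{j\geq0}\cjg u,u'\cjd_j$, where $\cjg\cdot,\cdot\cjd_j$ is the nonnegative form
\[
\cjg u,u'\cjd_j=\frac1{2\pi}\sum\int_0^\infty\cjg u,\Psi_{Q+iP,\nu,\tn}\cjd\cjg\Psi_{Q+iP,\nu',\tn'},u'\cjd F^{-1}_{Q+iP}(\nu,\nu')F^{-1}_{Q+iP}(\tn,\tn')\,\dd P .
\]
The sum runs over $|\nu|=|\nu'|$, $|\tn|=|\tn'|$ with $|\nu|+|\tn|=j$. The Shapovalov matrices $F_{Q+iP}$ are polynomial in $P$ and positive definite for real $P$.
\end{itemize}

\subsection{States with insertions and the DOZZ formula}
Let $X$ be the Gaussian free field on $\C$ with covariance $\ln\frac{|x|_+|y|_+}{|x-y|}$, where $|x|_+=\max(1,|x|)$. Let $M_\gamma$ be its multiplicative chaos, normalized by $\E[M_\gamma(\dd x)]=\dd x$. In the open unit disc $\D$ one has $X=P\varphi+X_\D$, where $P\varphi$ is the harmonic extension of $\varphi$ and $X_\D$ is an independent Dirichlet field with covariance $G_\D$. For a nonnegative functional $F$ of the field in $\D$ set
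\[
\mc U(F)(c,\varphi)=e^{-Qc}\,\E_\varphi\big[F(c+X)e^{-\mu e^{\gamma c}M_\gamma(\D)}\big].
\]
Let $\beta_i<Q$ and let $w_1,\dots,w_n\in\D$ be distinct. Take $F(\phi)=\prod_i\eps^{\beta_i^2/2}e^{\beta_i\phi_\eps(w_i)}$, where $\phi_\eps$ is the circle average. By the Girsanov theorem, $\mc U(F)$ converges as $\eps\to0$ to the positive function
\begin{equation}\label{defU}
\begin{split}
U_\bb(\bw)=\;&e^{\sigma_\bb c}\prod_i(1-|w_i|^2)^{\beta_i^2/2}e^{\beta_iP\varphi(w_i)}\prod_{i<j}e^{\beta_i\beta_jG_\D(w_i,w_j)}\\
&\times\E_\varphi\Big[\exp\Big(-\mu e^{\gamma c}\int_\D e^{\gamma\sum_i\beta_iG_\D(x,w_i)}M_\gamma(\dd x)\Big)\Big],
\end{split}
\end{equation}
where $\sigma_\bb=\sum_i\beta_i-Q$. For real $\alpha<Q$ one has $\Psi_\alpha=U_\alpha(0)$.

Suppose that $|w_i|\leq r_0<1$ for all $i$, and let $B$ be a closed disc contained in $\{r_0<|x|<1\}$. For every $m>0$, the expectation in \eqref{defU} is at most $\min(1,C_me^{-m\gamma c}\E_\varphi[M_\gamma(B)^{-m}])$. Since $M_\gamma(B)$ has negative moments of all orders \cite{RV}, we get
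\begin{equation}\label{Ubound}
\|e^{-a\rho}U_\bb(\bw)\|_{\mc H}\leq C_{a,r_0}\prod_{i<j}|w_i-w_j|^{-\beta_i\beta_j}\qquad\text{for all }a<\sigma_\bb .
\end{equation}

For $|z_i|>1$ put $U^*_\bb(\bz)=\prod_i|z_i|^{-4\Delta_{\beta_i}}\,U_\bb(1/\bar z_1,\dots,1/\bar z_n)$. If all the weights are smaller than $Q$ and their sum exceeds $2Q$, then \cite[Section 3]{GKRV}
\begin{equation}\label{gluing}
\Big\cjg\prod_jV_{\beta'_j}(w_j)\prod_iV_{\beta_i}(z_i)\Big\cjd_{\gamma,\mu}=\cjg U_{\bb'}(\bw),U^*_\bb(\bz)\cjd .
\end{equation}

Let $\Up=\Up_b$ be the entire function of \cite{ZZ}. It is jointly continuous in $(b,y)$ and satisfies
\begin{equation}\label{shift}
\Up(Q-y)=\Up(y),\qquad\Up(y+b)=l(by)b^{1-2by}\Up(y),\qquad\Up(y+\tfrac1b)=l(\tfrac yb)b^{\frac{2y}b-1}\Up(y).
\end{equation}
Its zeros, counted with multiplicity, are $-mb-n/b$ and $Q+mb+n/b$ for integers $m,n\geq0$. Uniformly for $\Re y$ in a compact set,
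\begin{equation}\label{stirling}
\ln|\Up(y)|=-|\operatorname{Im}y|^2\ln|\operatorname{Im}y|+O(|\operatorname{Im}y|^2)\qquad\text{as }|\operatorname{Im}y|\to\infty.
\end{equation}
With $K=\Lambda b^{2-2b^2}$ and $x=Q-\alpha$, the DOZZ constant is
\begin{equation}\label{dozz}
C(\alpha,\beta,Q-iP)=K^{(x-\beta+iP)/\gamma}\,\frac{\Up'(0)\Up(\alpha)\Up(\beta)\Up(iP)}{\prod_{\pm,\pm}\Up\big(\frac12(\beta\pm x\pm iP)\big)} .
\end{equation}
The key identity in the proof of the bootstrap formula in \cite{GKRV} is the following. For real $\alpha,\beta<Q$ with $\alpha+\beta>Q$, for $0<|w|<1$ and $P>0$,
\begin{equation}\label{threept}
\cjg U_{(\alpha,\beta)}(0,w),\Psi_{Q+iP,\nu,\tn}\cjd=\tfrac12C(\alpha,\beta,Q-iP)\,v_\nu v_\tn\,w^{|\nu|}\bar w^{|\tn|}\,|w|^{2(\Delta_{Q+iP}-\Delta_\alpha-\Delta_\beta)} .
\end{equation}
Here $v_\nu$ is a polynomial in $\Delta_\alpha,\Delta_\beta,\Delta_{Q+iP}$, equal to $1$ for the empty diagram.

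\begin{lemma}\label{lem:hat}
The family $\widehat\Psi_\alpha$ is entire, and $\widehat\Psi_{2Q-\alpha}=\widehat\Psi_\alpha\neq0$ for all $\alpha\in\C$. Moreover $\Psi_Q=0$ and $\widehat\Psi_Q=-\Psi_Q'\geq0$.
\end{lemma}
\begin{proof}
The symmetry follows from (E1). In the half-plane $\Re\alpha\leq Q$, the only zero of $N$ is a simple zero at $Q$, with $N'(Q)=-1$. Since $R(Q)=-1$, we have $\Psi_Q=0$. Thus $\widehat\Psi_\alpha$ has no pole, and $\widehat\Psi_Q=-\Psi'_Q$ is a limit of positive functions. For $\Re\alpha<Q$ we have $\Psi_\alpha\neq0$ by (E3). On the line $Q+i\R$ we use \eqref{threept}: when $\alpha,\beta<Q<\alpha+\beta$, the function \eqref{dozz} of $P\in\R$ vanishes only at $P=0$, and this zero is simple.
\end{proof}

\section{Leading terms and classification of the eigenfunctions}\label{sec:asympt}

In this section we show that every eigenfunction in $\cE$ behaves like a nonzero free field eigenfunction as $c\to-\infty$, and we deduce Theorem \ref{th:complete}. For $u\in\cE$ and $h\in\cF$ we write $u_h(c)=\cjg u(c,\cdot),h\cjd_{L^2(\Omega_\T)}$.

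\subsection{The leading term}
The first lemma says that the growth of a solution is governed by its components $u_h$.

\begin{lemma}\label{lem:agmon}
Let $a'<a$, $\lambda\in\C$ and $u\in\cE_a$. Assume that $(\bH-\lambda)u\in\cE'_{a'}$ and that $e^{a'\rho}u_h\in L^2(\R)$ for all $h\in\cF$. Then $u\in\cE_{a'}$.
\end{lemma}
\begin{proof}
For $\tau>0$ let $w(c)=\exp\big(a'\rho(c)+(a-a')\rho(c+\tau)\big)$ and $F=wu$. Then $F\in\mc D(\cQ)$ and $w^2u\in\cE_{-a}$. The functions $w'/w$, $we^{-a'\rho}$ and $(we^{-a'\rho})'$ are bounded uniformly in $\tau$, so $\|w^2u\|_{\cE_{-a'}}\leq C\cQ(F,F)^{1/2}$. By \eqref{forms},
\[
\cQ(F,F)=\Re\cQ(u,w^2u)+\tfrac12\|w'u\|^2\leq C_1\|F\|^2+C_2\cQ(F,F)^{1/2},
\]
where $C_1,C_2$ do not depend on $\tau$. Fix an integer $k>2C_1$ and let $\pi_k$ be the orthogonal projection onto $\cF_0\oplus\dots\oplus\cF_k$. Then
\[
\|F\|^2\leq\|\pi_kF\|^2+k^{-1}\cQ(F,F),\qquad\|\pi_kF\|\leq\|e^{a'\rho}\pi_ku\|<\infty .
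\]
Hence $\cQ(F,F)$ is bounded uniformly in $\tau$. As $\tau\to\infty$, $w$ increases to $e^{a'\rho}$, so $F\to e^{a'\rho}u$ in $\mc H$. Since $\cQ$ is closed, the limit lies in $\mc D(\cQ)$.
\end{proof}

Fix $\lambda\in\C$ and let $\kappa_j$ be as in Theorem \ref{th:complete}. Note that $\Re\kappa_j\to\infty$. We introduce the following finite dimensional spaces of solutions of $\bH^0u^0=\lambda u^0$:
\[
\mc N_\sigma=\bigoplus_{\Re\kappa_j=\sigma}e^{-\kappa_jc}\cF_j\quad(\sigma>0),\qquad
\mc N_0=\bigoplus_{\Re\kappa_j=0}\{y\,|\,y''=\kappa_j^2y\}\otimes\cF_j .
\]
The \emph{order} of $u\in\cE$ is $\inf\{a\,|\,u\in\cE_a\}$.

\begin{proposition}\label{prop:lead}
Let $u\in\cE$ be a nonzero solution of $\bH u=\lambda u$, and let $\sigma$ be its order.\\
1) We have $\sigma\geq0$, and there is a unique $u^0\in\mc N_\sigma$ such that $u-\chi u^0\in\cE_{\sigma-\delta}$ for some $\delta>0$. Moreover $u^0\neq0$. In particular, $u\in\cE_a$ if and only if $a>\sigma$.\\
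2) Let $\mathbf X$ be one of the operators $\bL_n,\tL_n$. If $\mathbf Xu=\zeta u$ for some $\zeta\in\C$, then $\mathbf X^0u^0=\zeta u^0$.
\end{proposition}
We call $u^0$ the \emph{leading term} of $u$.

\begin{proof}
1) Since $\bH$ has no eigenvector in $\mc H$, we have $u\notin\cE_0$, so $\sigma\geq0$. Choose $\delta\in(0,\gamma/4)$ such that none of the numbers $\pm\Re\kappa_j$ lies in $[\sigma-\delta,\sigma+\delta]\setminus\{\sigma\}$.

Let $h\in\cF_j$. Testing the equation against $k(c)h$ with $k\in C_c^\infty(\R)$ and using \eqref{Jbound}, we obtain
\[
u_h''-\kappa_j^2u_h=g,\qquad|g(c)|\leq Ce^{\gamma c/2}\|(Ju)(c)\| .
\]
Since $u\in\cE_{\sigma+\delta}$ and $2\delta<\gamma/2$, the function $e^{(\sigma-\delta)c}g$ belongs to $L^2(\R_-)$. Extend it by zero to $\R$. The symbol $(i\xi-\sigma+\delta)^2-\kappa_j^2$ has no real zero, so the Fourier transform produces a solution $y$ of $y''-\kappa_j^2y=g$ on $\R_-$ with $e^{(\sigma-\delta)c}y\in L^2(\R_-)$.

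The difference $u_h-y$ solves the homogeneous equation and lies in $e^{-(\sigma+\delta)c}L^2(\R_-)$. By the choice of $\delta$, each of its exponential terms either lies in $e^{-(\sigma-\delta)c}L^2(\R_-)$ or has an exponent of real part $-\sigma$. The second case requires $\Re\kappa_j=\sigma$. Letting $h$ run through orthonormal bases of the $\cF_j$, we obtain $u^0\in\mc N_\sigma$ such that $v=u-\chi u^0\in\cE_{\sigma+\delta}$ satisfies $e^{(\sigma-\delta)\rho}v_h\in L^2(\R)$ for all $h\in\cF$.

The function $(\bH^0-\lambda)(\chi u^0)$ has compact support in $c$, and $e^{(\sigma-\delta)\rho}J(\chi u^0)\in L^2$ by \eqref{Jbound}. Therefore $(\bH-\lambda)v\in\cE'_{\sigma-\delta}$, and Lemma \ref{lem:agmon} gives $v\in\cE_{\sigma-\delta}$. By the definition of the order, $u^0\neq0$. The remaining assertions hold because $\chi u^1\notin\cE_\sigma$ for every nonzero $u^1\in\mc N_\sigma$.

2) We have $(\mathbf X-\zeta)v\in\cE'_{\sigma-\delta}$. As in the previous paragraph, $\mathbf X(\chi u^0)-\chi\mathbf X^0u^0\in\cE'_{\sigma-\delta}$. It follows that $\chi(\mathbf X^0-\zeta)u^0\in\cE'_{\sigma-\delta}$. Pair this function with $k(c+\tau)h$, where $k\in C_c^\infty(\R)$ and $h\in\cF$. The result is $O(e^{(\sigma-\delta)\tau})$ as $\tau\to\infty$. For large $\tau$ it is also an exponential polynomial in $\tau$ whose exponents have real part $\sigma$, so it vanishes. Hence $(\mathbf X^0-\zeta)u^0=0$.
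\end{proof}

At order zero, only half of the free field solutions can occur.

\begin{lemma}\label{lem:wronskian}
The leading terms of the eigenfunctions of order $0$ span a subspace of $\mc N_0$ on which the nondegenerate sesquilinear form
\[
\omega(u^0,v^0)=\cjg\pl_cu^0(c),v^0(c)\cjd_{L^2(\Omega_\T)}-\cjg u^0(c),\pl_cv^0(c)\cjd_{L^2(\Omega_\T)}
\]
vanishes identically.
\end{lemma}
\begin{proof}
We may assume that $\mc N_0\neq\{0\}$, so that $\lambda$ is real. Then $\omega$ is a Wronskian, hence independent of $c$ and nondegenerate. Let $u,v$ be eigenfunctions of order $0$, and let $k(c)=1-\chi(c+\tau)$. Since $ku$ and $kv$ lie in every $\cE_a$,
\[
0=2\cQ(u,kv)-2\cQ(ku,v)=\int_\R k'(c)\big(\cjg\pl_cu,v\cjd_{L^2(\Omega_\T)}-\cjg u,\pl_cv\cjd_{L^2(\Omega_\T)}\big)\dd c .
\]
By Proposition \ref{prop:lead}, replacing $u,v$ with $u^0,v^0$ changes the integral by an amount that is exponentially small as $\tau\to\infty$. Since $\int k'=1$, we get $\omega(u^0,v^0)=0$.
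\end{proof}

\subsection{Proof of Theorem \ref{th:complete}}
Let $\mc S$ be the span of all the states $\pl_\alpha^m\Psi_{\alpha,\nu,\tn}$.

1) Let $d=\sum_{\Re\kappa_j<a}\dim\cF_j$, and filter $\ker(\bH-\lambda)\cap\cE_a$ by the order. By Proposition \ref{prop:lead}, the leading term embeds the graded piece of order $\sigma\in[0,a)$ linearly into $\mc N_\sigma$. For $\sigma=0$, the image has dimension at most $\frac12\dim\mc N_0$ by Lemma \ref{lem:wronskian}. Hence the eigenspace has dimension at most $d$.

For the lower bound we perturb $\lambda$ to $\lambda+i\eps^2$, which is not real for small $\eps>0$. For each $j$ with $\Re\kappa_j<a$, choose a square root $\kappa_j(\eps)$ of $\kappa_j^2-2i\eps^2$ which is holomorphic near $\eps=0$ and has positive real part for small $\eps>0$. If $\kappa_j=0$, this root is $(1-i)\eps$. The functions
\[
\eps\mapsto\Psi_{Q-\kappa_j(\eps),\nu,\tn},\qquad|\nu|+|\tn|=j,\quad\Re\kappa_j<a,
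\]
are holomorphic near $0$ with values in $\cE_a$, and they are eigenfunctions with eigenvalue $\lambda+i\eps^2$. Call them $u_1,\dots,u_d$. By (E3) they are linearly independent for small $\eps>0$, because the $\kappa_j(\eps)$ are then nonreal and have distinct positive real parts.

Thus $u_1\wedge\dots\wedge u_d$ vanishes to finite order at $\eps=0$. If this order is positive, there is a relation $\sum_ic_iu_i(0)=0$ with some $c_{i_0}\neq0$, and replacing $u_{i_0}$ with $\eps^{-1}\sum_ic_iu_i$ lowers the order by one. After finitely many such steps, $u_1(0),\dots,u_d(0)$ are linearly independent elements of $\ker(\bH-\lambda)\cap\cE_a$. They are linear combinations of Taylor coefficients of the original functions, so they lie in $\mc S$. This proves 1), and it also shows that every eigenfunction in $\cE$ belongs to $\mc S$.

2) The space $\mc S$ is spanned by the residues $\operatorname{Res}_{\alpha=\alpha_0}f(\alpha)\Psi_{\alpha,\nu,\tn}$, where $\alpha_0\in\C$ and $f$ is rational. On such a residue, $\bH-\lambda$ acts by multiplying $f$ by the nonzero polynomial $2\Delta_\alpha+|\nu|+|\tn|-\lambda$. So $\bH-\lambda$ maps $\mc S$ onto $\mc S$. Now suppose that $(\bH-\lambda)^mu=0$. By induction on $m$ we have $(\bH-\lambda)u\in\mc S$, hence $(\bH-\lambda)u=(\bH-\lambda)v$ for some $v\in\mc S$. Then $u-v$ is an eigenfunction, and so $u\in\mc S$.

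3) Let $u\neq0$ be primary of weights $(\Delta,\tilde\Delta)$. It is an eigenfunction with eigenvalue $\lambda=\Delta+\tilde\Delta$. Its leading term is a finite sum
\[
u^0=\sum_\alpha e^{(\alpha-Q)c}(h_\alpha+c\,h'_\alpha),\qquad h_\alpha,h'_\alpha\in\cF,
\]
over distinct $\alpha$ with $\Re\alpha\leq Q$. By Proposition \ref{prop:lead}, $u^0$ is annihilated by $\bL^0_n$ and $\tL^0_n$ for all $n>0$. Looking at the coefficient of $ce^{(\alpha-Q)c}$ and using Lemma \ref{lem:free}, we find that $h'_\alpha$ is constant. Functions of $c$ alone are annihilated by these operators, so the same lemma then shows that $h_\alpha$ is constant. Hence $u^0$ depends only on $c$. On such functions $\bL_0^0=\tL_0^0$, and Proposition \ref{prop:lead} gives $\Delta=\tilde\Delta$.

It also follows that every nonzero primary state of weights $(\Delta,\Delta)$ has order $\Re\kappa_0$, and that the leading term embeds the space of these states into the summand $j=0$ of $\mc N_{\Re\kappa_0}$. If $\Re\kappa_0>0$, this summand is a line. If $\Re\kappa_0=0$, it is a plane on which $\omega$ is nondegenerate, and the image has dimension at most one by Lemma \ref{lem:wronskian}. Finally, $\widehat\Psi_\alpha$ is a nonzero primary state of weights $(\Delta_\alpha,\Delta_\alpha)$ by (E2) and Lemma \ref{lem:hat}. \qed

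\section{Fusion asymptotics of the correlation functions}\label{sec:fusion}

The goal of this section is to extract the factor $\Up(\alpha)$ of the DOZZ formula from $G_\alpha$, for values of $\alpha$ that may be arbitrarily negative.

\subsection{Analytic continuation and Ward identities}
Assume that $\sigma_\bb>0$. By \eqref{gluing} and M\"obius covariance \cite[Theorem 3.5]{DKRV}, for $0<Q-\alpha<\sigma_\bb$ and any $\varrho>\max_i|z_i|^{-1}$,
\begin{equation}\label{Gext}
G_\alpha(\bz)=\varrho^{2\Delta_\alpha+2\sum_i\Delta_{\beta_i}}\cjg\Psi_\alpha,U_\bb^*(\varrho\bz)\cjd .
\end{equation}
By (E1) and \eqref{Ubound}, this formula extends $G_\alpha(\bz)$ holomorphically to the strip $|\Re\alpha-Q|<\sigma_\bb$. The extension does not depend on $\varrho$, and it is homogeneous in $\bz$ of degree $-2\Delta_\alpha-2\sum_i\Delta_{\beta_i}$.

The next lemma is the Ward identity of \cite{GKRV}. We need it in the whole strip, so we include a derivation from the Feynman--Kac formula of \cite{BGKRV}.

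\begin{lemma}\label{lem:ward}
Let $|\Re\alpha-Q|<\sigma_\bb$, and write $D_\nu=D_{\nu_k}\cdots D_{\nu_1}$. As distributions on the set of distinct points with $|z_i|>1$,
\[
\cjg\Psi_{\alpha,\nu,\tn},U^*_\bb(\bz)\cjd=D_\nu\bar D_\tn G_\alpha(\bz).
\]
\end{lemma}
\begin{proof}
Let $f_t$ be the flow of the vector field $-(\omega z+\eta z^{m+1})\pl_z$, where $m\geq1$, $\eta\in\{0,1,i\}$ and $\omega>0$ is large. By \cite[Theorem 1.1]{BGKRV}, the semigroup $P_t=e^{-t(\omega\bH+\eta\bL_m+\bar\eta\tL_m)}$ is given by
\[
P_tF(c,\varphi)=|f_t'(0)|^{\frac{Q^2}2}\E_\varphi\Big[F\Big(\big(c+X\circ f_t+Q\ln\tfrac{|f_t'|}{|f_t|}\big)\big|_\T\Big)e^{-\mu e^{\gamma c}\int_{\D\setminus f_t(\D)}|x|^{-\gamma Q}M_\gamma(\dd x)}\Big].
\]
The mean over $\T$ of the argument of $F$ is $c+B_t$, where $B_t$ is the mean of $X_\D\circ f_t$. The variance of $B_t$ is $-\ln|f_t'(0)|$, and $\E[B_tX_\D(x)]=-\ln|x|$ for $x\in\D\setminus f_t(\D)$ \cite[Section 2.5]{BGKRV}. Applying the Girsanov theorem to the factor $e^{-QB_t}$, we get
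\[
P_t(e^{-Qc}F)=e^{-Qc}\,\E_\varphi\Big[F\big((c+X\circ f_t+Q\ln|f_t'|)|_\T\big)\,e^{-\mu e^{\gamma c}M_\gamma(\D\setminus f_t(\D))}\Big].
\]
The Markov property of $X$ in $f_t(\D)$ and the change of coordinates formula for $M_\gamma$ then give $P_t\,\mc U(F)=\mc U(F_t)$, where $F_t(\phi)=F(\phi\circ f_t+Q\ln|f_t'|)$.

Take for $F$ the product of regularized exponentials and let $\eps\to0$, as in \eqref{defU}. The image under $f_t$ of the disc of radius $\eps$ around $w_i$ has conformal radius $\eps|f_t'(w_i)|$, so the $i$-th insertion acquires the factor $|f_t'(w_i)|^{\beta_iQ-\beta_i^2/2}$. Thus
\begin{equation}\label{cov}
P_tU_\bb(\bw)=\prod_i|f_t'(w_i)|^{2\Delta_{\beta_i}}\,U_\bb\big(f_t(w_1),\dots,f_t(w_n)\big).
\end{equation}

For a test function $k$ on the set of distinct points of $\D$, put $U[k]=\int U_\bb(\bw)k(\bw)\dd\bw$. By \eqref{cov}, $P_tU[k]=U[k_t]$, where $k_t$ is a test function depending smoothly on $t$. Taking $\eta=0$, we see that $U[k]=e^{-t\bH}U[k']$ for some small $t>0$ and some test function $k'$. Together with \eqref{Ubound}, this gives $U[k]\in\cE_{-a}$ for all $a<\sigma_\bb$. Differentiating at $t=0$ and separating the coefficients of $\eta$ and $\bar\eta$, we obtain
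\[
\bL_mU_\bb(\bw)=\sum_i\big(w_i^{m+1}\pl_{w_i}+(m+1)\Delta_{\beta_i}w_i^m\big)U_\bb(\bw)
\]
as distributions in $\bw$, and the conjugate formula for $\tL_m$.

Now let $u$ and $\bL_{-m}u$ belong to $\cE_a$ with $a<\sigma_\bb$. Then $\cjg\bL_{-m}u,U[k]\cjd=\cjg u,\bL_mU[k]\cjd$. After the substitution $\bar w_i=1/z_i$, this reads $\cjg\bL_{-m}u,U^*_\bb(\bz)\cjd=D_m\cjg u,U^*_\bb(\bz)\cjd$. The same holds for $\tL_{-m}$ and $\bar D_m$, and the lemma follows by induction.
\end{proof}

\subsection{The contribution of the bottom of the spectrum}\label{sec:bottom}
Fix $A_0>Q$ and let $\mc O=\{\alpha\in\C\,|\,|\alpha-Q|<A_0\}$. We take $\bb=(\beta,\bb')\in(0,Q)^n$ with $\sigma_{\bb'}>A_0$, and we write $\bz=(z_1,\bz')$. Let $\mc K$ be the span of the products $k_1(w)k_2(\bz')$, where $k_1$ is a test function on $\{\frac14<|w|<\frac12\}$ and $k_2$ is a test function on the set of distinct points of modulus greater than $1$. For $k\in\mc K$ and $t\geq0$ we define
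\[
g^k_\alpha(t)=\int G_\alpha(e^{-t}w,\bz')\,k(w,\bz')\,\dd w\,\dd\bz' .
\]
With $x=Q-\alpha$, we also put
\[
\begin{gathered}
E(\alpha)=\tfrac12Q^2-2\Delta_\alpha-2\Delta_\beta,\qquad Y(\alpha)=\Up\Big(\frac{\beta-x}2\Big)\Up\Big(\frac{\beta+x}2\Big),\\
\mc M_\alpha(k)=\int|w|^{E(\alpha)}\cjg\widehat\Psi_Q,U^*_{\bb'}(\bz')\cjd\,k(w,\bz')\,\dd w\,\dd\bz'.
\end{gathered}
\]
By Lemma \ref{lem:hat}, $\mc M_\alpha(k)>0$ if $\alpha$ is real and $k$ is nonnegative and nonzero.

We call a real number $\alpha_0\in\mc O$ \emph{non-resonant} if $(\beta\pm(Q-\alpha_0)-2\xi)^2\notin2\Z$ for both signs and every zero $\xi$ of $\Up$. This implies $Y(\alpha_0)\neq0$. For a given $\alpha_0$, the condition excludes only countably many $\beta$.

\begin{proposition}\label{prop:fusion}
Let $\alpha_0\in\mc O$ be non-resonant. Let $m\in\{0,1\}$, and assume that $\Up(\alpha_0)=0$ if $m=1$. There is a polynomial $p$ with no zero in $-E(\alpha_0)+\Z$ such that, for every polynomial $q$ divisible by $p$ and every $k\in\mc K$,
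\[
\lim_{t\to\infty}t^{3/2}e^{tE(\alpha_0)}\,q(\pl_t)\,\pl_\alpha^mg^k_\alpha(t)\big|_{\alpha=\alpha_0}
=C_\beta\,q(-E(\alpha_0))\,\frac{K^{(Q-\alpha_0)/\gamma}\,\Up^{(m)}(\alpha_0)}{Y(\alpha_0)^2}\,\mc M_{\alpha_0}(k),
\]
where $C_\beta=(32\pi)^{-1/2}K^{-\beta/\gamma}\Up'(0)^2\Up(\beta)\neq0$.
\end{proposition}

The operator $q(\pl_t)$ removes the discrete terms of the operator product expansion, which would otherwise dominate.

\begin{proof}
Let $L\geq1$ be an integer, to be chosen later. In this proof $A$ denotes a constant depending only on $\gamma$, $\bb$ and $A_0$. The constants $C$ and $t_0$ may also depend on $L$, on $k$ and on the polynomials involved.

\emph{Step 1: a bound on the whole disc.} Apply \eqref{Gext} to $(e^{-t}w,\bz')$ with $\varrho=8e^t$. The reflected points have modulus at most $\frac12$ and mutual distances at least $e^{-t}/C$. So \eqref{Ubound} gives
\begin{equation}\label{crude}
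|g^k_\alpha(t)|\leq Ce^{At},\qquad\alpha\in\mc O .
\end{equation}
We have $\pl_tg^k_\alpha=g_\alpha^{k'}$ with $k'=\operatorname{div}_w(wk)\in\mc K$. Hence the same bound holds for all $t$-derivatives.

\emph{Step 2: an expansion on an interval.} Let $I\subset(Q-\beta,Q)$ be a compact interval of positive length. For $\alpha\in I$, \eqref{gluing} and (E4) give $g^k_\alpha(t)=\sum_{j\geq0}T_j(\alpha,t)$, where
\[
T_j(\alpha,t)=\int\cjg U_{(\alpha,\beta)}(0,e^{-t}w),U^*_{\bb'}(\bz')\cjd_j\,k(w,\bz')\,\dd w\,\dd\bz' .
\]
Let $\|\cdot\|_j$ be the seminorm associated with $\cjg\cdot,\cdot\cjd_j$. By \eqref{threept},
\[
\|U_{(\alpha,\beta)}(0,e^{-t}w)\|_j\leq e^{-t(E(\alpha)+j)}\|U_{(\alpha,\beta)}(0,w)\|_j .
\]
The Cauchy--Schwarz inequality and \eqref{Ubound}, whose constant is locally uniform in the weights, then give
\begin{equation}\label{fine}
\Big|g^k_\alpha(t)-\sum_{j<L}T_j(\alpha,t)\Big|\leq Ce^{(A-L)t},\qquad\alpha\in I .
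\end{equation}
As in Step 1, the same bound holds for all $t$-derivatives. Using \eqref{threept} again, we can write
\begin{equation}\label{Tj}
T_j(\alpha,t)=\int_0^\infty C(\alpha,\beta,Q-iP)\,\phi_j(\alpha,P)\,e^{-t(E(\alpha)+j+P^2/2)}\,\dd P ,
\end{equation}
where $\phi_j$ is continuous on $\C\times[0,\infty)$ and entire in $\alpha$. By (E4) applied to $U^*_{\bb'}$, the function $\sup_{\alpha\in\mc O}|\phi_j(\alpha,P)|$ is bounded by a polynomial in $P$ times an element of $L^2(\R_+)$. Since $\Psi_{Q+iP}=-iP\widehat\Psi_Q+O(P^2)$, we have, as $P\to0$,
\begin{equation}\label{phi0}
\phi_0(\alpha,P)=\frac1{4\pi}\int|w|^{E(\alpha)+P^2/2}\cjg\Psi_{Q+iP},U^*_{\bb'}(\bz')\cjd\,k\,\dd w\,\dd\bz'=-\frac{iP}{4\pi}\mc M_\alpha(k)+O(P^2).
\end{equation}

\emph{Step 3: removal of the poles.} For $\alpha\in\mc O$ and real $P$, the four arguments in the denominator of \eqref{dozz} have real part in $[-A_0,A_0]$. Let $\xi$ run over the zeros of $\Up$ in this interval, with multiplicity, and define
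\[
p_\alpha(Z)=\prod_{j=0}^{L-1}\prod_\xi\prod_\pm\Big((\beta\pm x-2\xi)^2-2\big(Z+E(\alpha)+j\big)\Big).
\]
This is a polynomial in $(\alpha,Z)$. By non-resonance, $p_{\alpha_0}$ has no zero in $-E(\alpha_0)+\Z$.

Let $q_0$ be any polynomial and let $j<L$. The operator $q_0(\pl_t)p_\alpha(\pl_t)$ multiplies the integrand of \eqref{Tj} by a polynomial in $(\alpha,P)$ which is divisible by
\[
\prod_\xi\prod_\pm\big((\beta\pm x-2\xi)^2+P^2\big)=\prod_\xi\prod_{\pm,\pm}(\beta\pm x\pm iP-2\xi).
\]
This factor cancels all the poles of $C(\alpha,\beta,Q-iP)/\Up(\alpha)$ on $\mc O\times\R$. By \eqref{stirling}, that quotient is $O(e^{CP^2})$ for large $P$, uniformly in $\alpha\in\mc O$, because the terms $P^2\ln P$ of the numerator and denominator cancel. So, for $t\geq t_0$, the resulting integral converges uniformly on $\mc O$. We conclude that
\[
q_0(\pl_t)p_\alpha(\pl_t)\sum_{j<L}T_j(\alpha,t)=\Up(\alpha)\,h_\alpha(t)\qquad\text{for }\alpha\in I,\ t\geq t_0,
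\]
where $h_\alpha(t)$ is holomorphic on $\mc O$ and bounded there by $Ce^{At}$.

At $\alpha=\alpha_0$, the terms with $j\geq1$ contribute $O(e^{-t(E(\alpha_0)+1)})$ to $h_{\alpha_0}(t)$. For $j=0$ we apply Laplace's method, using \eqref{dozz}, \eqref{phi0}, the expansion $\Up(iP)=iP\Up'(0)+O(P^2)$, and $\int_0^\infty P^2e^{-tP^2/2}\dd P=\sqrt{\pi/2}\,t^{-3/2}$. This gives
\begin{equation}\label{laplace}
\lim_{t\to\infty}t^{3/2}e^{tE(\alpha_0)}h_{\alpha_0}(t)=C_\beta\,(q_0p_{\alpha_0})(-E(\alpha_0))\,\frac{K^{(Q-\alpha_0)/\gamma}}{Y(\alpha_0)^2}\,\mc M_{\alpha_0}(k).
\end{equation}

\emph{Step 4: interpolation.} For $t\geq t_0$, define a holomorphic function of $\alpha\in\mc O$ by
\begin{equation}\label{rem}
\mc R_\alpha(t)=q_0(\pl_t)p_\alpha(\pl_t)g^k_\alpha(t)-\Up(\alpha)h_\alpha(t).
\end{equation}
It is bounded by $Ce^{At}$ on $\mc O$ by \eqref{crude}, and by $Ce^{(A-L)t}$ on $I$ by \eqref{fine}. Fix a closed disc $\mc O'\subset\mc O$ centred at $\alpha_0$. The harmonic measure of $I$ in $\mc O\setminus I$, extended by $1$ on $I$, is bounded below on $\mc O'$ by some $\vartheta>0$. The two-constants theorem \cite[Section 4.3]{Ra} yields
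\[
|\mc R_\alpha(t)|\leq Ce^{(A-\vartheta L)t},\qquad\alpha\in\mc O' .
\]
Neither $A$ nor $\vartheta$ depends on $L$, $k$ or $q_0$. We now fix $L$ such that $\vartheta L-A\geq E(\alpha_0)+1$. By the Cauchy estimate, both $\mc R_\alpha(t)$ and $\pl_\alpha\mc R_\alpha(t)$ are then $O(e^{-t(E(\alpha_0)+1)})$ at $\alpha=\alpha_0$.

\emph{Step 5: conclusion.} Take $p=p_{\alpha_0}^2$, and let $q=q_1p$. For $m=0$, apply \eqref{laplace} and \eqref{rem} with $q_0=q_1p_{\alpha_0}$. For $m=1$, we write, at $\alpha=\alpha_0$ and with all polynomials evaluated at $\pl_t$,
\[
q\,\pl_\alpha g^k_\alpha=\pl_\alpha\big(q_1p_{\alpha_0}\,p_\alpha g^k_\alpha\big)-q_1(\pl_\alpha p_\alpha)\,p_{\alpha_0}g^k_{\alpha_0}.
\]
Since $\Up(\alpha_0)=0$, \eqref{rem} shows that the second term is $O(e^{-t(E(\alpha_0)+1)})$. Up to an error of the same size, the first term equals $\Up'(\alpha_0)h_{\alpha_0}(t)$, with $q_0=q_1p_{\alpha_0}$. The result follows from \eqref{laplace}.
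\end{proof}

\subsection{Continuity in the coupling constant}
The following lemma is needed only for certain rational values of $\gamma^2$.

\begin{lemma}\label{lem:cont}
Let $\beta_1=\dots=\beta_n=\frac12$. Then $G_\alpha(\bz)$ and $\pl_\alpha G_\alpha(\bz)$ are jointly continuous in $(\gamma,\alpha,\bz)$ on the set where $\gamma\in(0,2)$ and $2Q-\frac n2<\alpha<\frac12$.
\end{lemma}
\begin{proof}
Put $\varsigma=(\alpha+\frac n2-2Q)/\gamma>0$ and $\tau(x)=\ln(|x|_+/|x|)\geq0$. By \cite{DKRV},
\[
G_\alpha(\bz)=\gamma^{-1}\mu^{-\varsigma}\Gamma(\varsigma)\prod_i|z_i|^{-\alpha/2}\prod_{i<j}|z_i-z_j|^{-1/4}\;\E[Z^{-\varsigma}],
\]
where $Z=\int f\,\dd M_\gamma$ and $f(x)=|x|_+^{-4}e^{\gamma\alpha\tau(x)}\prod_i(|x|_+/|x-z_i|)^{\gamma/2}$. For each $m\geq0$, the function $\tau^mf$ depends continuously on the parameters in $L^1(\dd x)$.

Let $\psi\geq0$ be a test function supported away from $\T$. Off $\T$ the covariance of $X$ is $-\ln|x-y|$ plus a smooth function, so $\gamma\mapsto\int\psi\,\dd M_\gamma$ has an analytic version on $(0,2)$ by \cite[Theorem 6.1]{JSW}. It is nonnegative with constant expectation, so it is continuous in $L^1(\mathbb P)$ by Scheff\'e's lemma. Such test functions span a dense subspace of $L^1(\dd x)$, and $\E|\int\psi\,\dd M_\gamma|\leq\|\psi\|_{L^1}$ for every $\psi\in L^1(\dd x)$. It follows that $Z$, $\pl_\alpha Z$ and $\pl^2_\alpha Z$ depend continuously on the parameters in $L^1(\mathbb P)$.

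The negative moments of $M_\gamma(B)$, for a disc $B$, are finite, and they are nondecreasing in $\gamma$ by Kahane's convexity inequality \cite{RV}. Hence all negative moments of $Z$ are locally bounded in the parameters. We also have
\[
Z^{-\varsigma}|\ln Z|\leq C(1+Z^{-\varsigma-1}),\qquad Z^{-\varsigma-1}\pl_\alpha Z\leq Z^{-\varsigma-1/2}(\pl_\alpha^2Z)^{1/2}.
\]
By H\"older's inequality, the variables $Z^{-\varsigma}$, $Z^{-\varsigma}\ln Z$ and $Z^{-\varsigma-1}\pl_\alpha Z$ are locally bounded in $L^{3/2}(\mathbb P)$. They are continuous in probability, so their expectations are continuous.
\end{proof}

\section{Higher equations of motion}\label{sec:hem}

In this section we prove Theorem \ref{th:hem} and Corollary \ref{cor:pde}. We fix $r,s\geq1$ and write
\[
\bS=\bS_{r,s},\qquad\tS=\tS_{r,s},\qquad\alpha_*=\alpha_{r,s},\qquad\alpha'=Q-|rb-s/b| .
\]
Thus $\alpha'\leq Q$ is either $\alpha_{-r,s}$ or $2Q-\alpha_{-r,s}$, and $\widehat\Psi_{\alpha'}=\widehat\Psi_{\alpha_{-r,s}}$.

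\subsection{Singular vectors}
We use two classical facts of Feigin and Fuchs \cite{FF}; see also \cite{IK}. First, the coefficients of $\bS$ are real Laurent polynomials in $b^2$. Second, let $d_{r,s}$ be obtained from $\bS$ by replacing each $\bL_{-m}$ with $d_m=-w^{1-m}\pl_w+(m-1)\Delta_\beta w^{-m}$. For $\zeta\in\C$ and $h=\Delta_{Q+\zeta}-\Delta_{\alpha_*}-\Delta_\beta$, one has
\begin{equation}\label{FF}
d_{r,s}w^h=\prod_{j=0}^{r-1}\prod_{k=0}^{s-1}\Big(\frac{\zeta^2}4-\Big(y+jb+\frac kb\Big)^2\Big)\,w^{h-rs},\qquad y=\frac{\beta-rb-s/b}2 .
\end{equation}
This is also formula (5.12) of \cite{Za}. We denote by $\mc P$ the value of the product at $\zeta=0$.

\begin{proposition}\label{prop:primary}
We have $\bS\Psi_{\alpha_*}=\tS\Psi_{\alpha_*}=0$, and there is a constant $\ell\in\C$ such that $\bS\tS\Psi'_{\alpha_*}=\ell\,\widehat\Psi_{\alpha'}$. Moreover, for every $\bb\in(-\infty,Q)^n$ with $\alpha_*+\sum_i\beta_i>2Q$,
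\begin{equation}\label{pde}
D_{r,s}\bar D_{r,s}\,\pl_\alpha G_\alpha\big|_{\alpha=\alpha_*}=\ell\,\widehat G_{\alpha'}
\end{equation}
as distributions on the set of distinct points of $\C\setminus\{0\}$.
\end{proposition}
The first assertion was proved by a different method in \cite{BW1}.

\begin{proof}
By (E2), $\bS\Psi_{\alpha_*}$ is primary of weights $(\Delta_{\alpha_*}+rs,\Delta_{\alpha_*})$. It therefore vanishes by Theorem \ref{th:complete}. The same argument applies to $\tS\Psi_{\alpha_*}$.

Let $u=\bS\tS\Psi'_{\alpha_*}=\pl_\alpha(\bS\tS\Psi_\alpha)|_{\alpha=\alpha_*}$, and let $m>0$. In the Verma module with highest weight vector $v_\Delta$, the vector $\bL_m\bS v_\Delta$ is polynomial in $\Delta$ and vanishes at $\Delta=\Delta_{\alpha_*}$. By (E2),
\[
\bL_m\bS\tS\Psi_\alpha=(\Delta_\alpha-\Delta_{\alpha_*})\,\mathbf X_m(\Delta_\alpha)\,\tS\Psi_\alpha ,
\]
where $\mathbf X_m(\Delta)$ is a finite linear combination of the $\bL_{-\nu}$ with coefficients polynomial in $\Delta$. Since $\tS\Psi_{\alpha_*}=0$, the right-hand side vanishes to second order at $\alpha_*$. So $\bL_mu=0$, and likewise $\tL_mu=0$. Next, differentiate the identity $\bL_0\bS\tS\Psi_\alpha=(\Delta_\alpha+rs)\bS\tS\Psi_\alpha$ at $\alpha_*$. Since $\bS\tS\Psi_{\alpha_*}=0$, we get $\bL_0u=\Delta_{\alpha'}u$, and likewise for $\tL_0$. Theorem \ref{th:complete} now gives $u=\ell\,\widehat\Psi_{\alpha'}$ for some $\ell\in\C$.

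By Lemma \ref{lem:ward}, both \eqref{pde} and $D_{r,s}\bar D_{r,s}G_{\alpha_*}=0$ hold in the region $|z_i|>1$. The distribution $D_{r,s}\bar D_{r,s}G_\alpha$ is homogeneous of degree $-2(\Delta_\alpha+rs+\sum_i\Delta_{\beta_i})$, so it vanishes everywhere when $\alpha=\alpha_*$. Its $\alpha$-derivative at $\alpha_*$ is therefore homogeneous, of the same degree as $\widehat G_{\alpha'}$. Hence \eqref{pde} holds everywhere.
\end{proof}

\subsection{Computation of the constant}
It remains to show that $\ell=\widehat B_{r,s}$. Define
\[
\widehat\Up(\alpha)=\frac{K^{x/\gamma}\Up(\alpha)}{N(\alpha)}=b^{x/b-bx}\,\Gamma(1+bx)\,\Gamma(1+x/b)\,\frac{\Up(x)}x,\qquad x=Q-\alpha .
\]
By \eqref{shift} this function is even in $x$. For $x\geq0$ it is jointly continuous in $(b,x)$, and it vanishes exactly when $\alpha=\alpha_{j,k}$ for some $j,k\geq1$. The two identities below are those of \cite[Section 5]{Za}, in our normalization.

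\begin{lemma}\label{lem:ups}
We have $Y(\alpha_*)=\mc P\,Y(\alpha')$ and $K^{(Q-\alpha_*)/\gamma}\,\Up'(\alpha_*)=\widehat B_{r,s}\,\widehat\Up(\alpha')$.
\end{lemma}
\begin{proof}
From \eqref{shift} and $l(1+x)=-x^2l(x)$ we get $\Up(v)\Up(v+b+\frac1b)=-v^2\,\Up(v+b)\Up(v+\frac1b)$. Multiply these identities over $v=y+jb+k/b$, for $0\leq j<r$ and $0\leq k<s$. The product telescopes to
\[
\Up(y)\Up(y+rb+s/b)=\mc P\,\Up(y+rb)\Up(y+s/b),
\]
which is the first claim.

Both sides of the second claim are continuous in $b$, so we may assume that $b^2$ is irrational. Apply the shift by $b$ in \eqref{shift} $2r$ times, starting from $\alpha_*+\eps$:
\[
\Up(\alpha_{-r,s}+\eps)=\Up(\alpha_*+\eps)\prod_{j=1-r}^rl(1-s+jb^2+b\eps)\,b^{2s-1-2jb^2-2b\eps}.
\]
As $\eps\to0$ we have $b\eps\,l(1-s+b\eps)\to(-1)^{s-1}/((s-1)!)^2$. Since $l(x)l(1-x)=1$, it follows that
\[
K^r\frac{\Up'(\alpha_*)}{\Up(\alpha_{-r,s})}=\Lambda^rb^{1+4r-4rs}\,(-1)^{s-1}((s-1)!)^2\prod_{\substack{1-r\leq j\leq r\\ j\neq0}}l(s-jb^2).
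\]
Now $l(s-x)l(s+x)=\prod_{|k|<s}(k-x)(k+x)$ and $(-1)^{s-1}((s-1)!)^2=\prod_{0<|k|<s}k$. Pairing $j$ with $-j$, we find that the right-hand side is the constant $B_{r,s}$ of \eqref{hemZ}. The claim follows because $\widehat B_{r,s}=B_{r,s}N(\alpha_{-r,s})$ and $\alpha_{-r,s}-\alpha_*=r\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hem} and Corollary \ref{cor:pde}]
We work in the setting of Section \ref{sec:bottom} with $A_0=rb+s/b+1$. Choose $\beta\in(0,Q)$ such that both $\alpha_*$ and $\alpha'$ are non-resonant, and let $k\in\mc K$ be nonnegative and nonzero.

In the variable $w=e^tz_1$ we have $D_m=e^{mt}d_m+D_m'$, where $D'_m$ acts only on $\bz'$. Testing \eqref{pde} against $k(w,\bz')$ therefore gives
\begin{equation}\label{tested}
\sum_{j=0}^{2rs}e^{jt}\,\pl_\alpha g_\alpha^{k^{(j)}}(t)\big|_{\alpha=\alpha_*}=\ell\,\lim_{\alpha\to\alpha'}\frac{g^k_\alpha(t)}{N(\alpha)} .
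\end{equation}
Here the functions $k^{(j)}\in\mc K$ do not depend on $t$, and $k^{(2rs)}$ is the image of $k$ under the transpose of $d_{r,s}\bar d_{r,s}$. Since $E(\alpha')=E(\alpha_*)-2rs$, formula \eqref{FF} with $\zeta=0$ gives
\[
\mc M_{\alpha_*}(k^{(2rs)})=\mc P^2\,\mc M_{\alpha'}(k).
\]

Let $p_*$ be the polynomial given by Proposition \ref{prop:fusion} at $\alpha_*$ with $m=1$; note that $\Up(\alpha_*)=0$. Let $p_\circ$ be the polynomial given at $\alpha'$, with $m=0$ if $\alpha'<Q$ and $m=1$ if $\alpha'=Q$. Set
\[
q(Z)=p_\circ(Z)\prod_{j=0}^{2rs}p_*(Z-j).
\]
Then $q(-E(\alpha'))\neq0$. Apply $q(\pl_t)$ to \eqref{tested}, multiply by $t^{3/2}e^{tE(\alpha')}$, and let $t\to\infty$. We have $q(\pl_t)e^{jt}=e^{jt}q(\pl_t+j)$, and $q(\cdot+j)$ is divisible by $p_*$, so Proposition \ref{prop:fusion} applies to every term. The terms with $j<2rs$ tend to $0$. Dividing the limit by $C_\beta\,q(-E(\alpha'))\,\mc M_{\alpha'}(k)\neq0$, we obtain
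\[
\frac{\mc P^2\,K^{(Q-\alpha_*)/\gamma}\,\Up'(\alpha_*)}{Y(\alpha_*)^2}=\ell\,\frac{\widehat\Up(\alpha')}{Y(\alpha')^2} .
\]
By Lemma \ref{lem:ups}, this says that $(\ell-\widehat B_{r,s})\,\widehat\Up(\alpha')=0$. Hence $\ell=\widehat B_{r,s}$ whenever $\widehat\Up(\alpha')\neq0$. This covers every irrational $\gamma^2$, and every $\gamma$ for which $\alpha'>0$.

Suppose finally that $\widehat\Up(\alpha')=0$ for $\gamma=\gamma_0$. Then $\alpha'\leq0$ at $\gamma_0$. We now take $\beta_1=\dots=\beta_n=\frac12$ in \eqref{pde}, with $n$ so large that $\alpha_*+\frac n2>2Q$ for $\gamma$ near $\gamma_0$. For such $\gamma$ with $\gamma^2$ irrational, \eqref{pde} holds with the constant $\widehat B_{r,s}$. The numbers $\widehat B_{r,s}$ and $N(\alpha')>0$, and the coefficients of $D_{r,s}$, are continuous in $\gamma$. By Lemma \ref{lem:cont} we may let $\gamma\to\gamma_0$ in the sense of distributions. At $\gamma_0$, equation \eqref{pde} thus holds both with $\ell$ and with $\widehat B_{r,s}$. Since $\widehat G_{\alpha'}>0$, the two constants are equal.

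Together with Proposition \ref{prop:primary}, this proves \eqref{hem} and Corollary \ref{cor:pde}. By Lemma \ref{lem:hat}, the state \eqref{hem} vanishes exactly when $\widehat B_{r,s}=0$. The factor $\Pi_{r,s}$ vanishes exactly when $b^2=k/j$ with $1\leq j<r$ and $1\leq k<s$. The two reciprocal Gamma factors add the cases $j=r$, $k<s$ and $j<r$, $k=s$.
\end{proof}

\end{document}
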